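# Deterministic Sorting and Selection in Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a constant factor, how many comparisons a deterministic algorithm needs to sort $n$ items in $r$ rounds, for every fixed $r$. The answer is $\Theta(n^{1+1/r}(\log n)^{1-1/r})$. The best previous bounds date from 1988 and do not match for any $r\ge2$. We improve the upper bound for all $r\ge2$ and the lower bound for all $r\ge3$.

We also settle the median, which takes $\Theta(n^{1+\alpha}(\log n)^{1-\alpha})$ comparisons, where $\alpha=1/(2^r-1)$. For top-$k$ and sorted top-$k$ we get tight bounds for all $k$ when $r=2$, and for large $k$ when $r\ge3$.

The algorithms rest on a one-round comparison graph that is optimal up to a constant factor and outperforms random graphs. In particular, any $\omega(n\log n)$ budget of non-adaptive comparisons suffices to determine almost all pairwise relations in the worst case.

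## 1 Introduction

Sorting and selection are the basic tasks of rank aggregation from pairwise comparisons. When comparisons are made one at a time, their costs are classical: $\Theta(n\log n)$ and $\Theta(n)$. On a parallel machine or a crowdsourcing platform, however, comparisons are issued in batches, and each batch causes a delay. The model of Valiant [Val75] captures this. An algorithm has $r$ rounds, and we ask for its sample complexity, meaning the total number of comparisons.

Randomized sorting in this model takes $\Theta(n^{1+1/r})$ comparisons [AAV86, AA88b]. Braverman, Mao and Peres [BMP19] extended the theory to sorted top-$k$, where the best $k$ items must be listed in order. They asked for noiseless bounds that are tight up to constant factors beyond two rounds. Their algorithms are randomized, and use random pivots to cut the hidden order into short pieces.

For deterministic algorithms the same question goes back to Häggkvist and Hell [HH81]. To our knowledge it has remained open even for sorting in two rounds. Alon and Azar [AA88a] proved that determinism costs at least a factor $(\log n)^{1/r}$, while the best algorithms lose a larger power of $\log n$ [Bol88].

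In this paper we close the gap for every fixed $r$, as shown in Table 1.

| Rounds | Previous lower bound [AA88a] | Previous upper bound [Bol88] | This paper |
|---|---|---|---|
| $2$ | $n^{3/2}(\log n)^{1/2}$ | $n^{3/2}\dfrac{\log n}{(\log\log n)^{1/2}}$ | $\Theta\big(n^{3/2}(\log n)^{1/2}\big)$ |
| $r\ge3$ | $n^{1+1/r}(\log n)^{1/r}$ | $n^{1+1/r}\dfrac{(\log n)^{2-2/r}}{(\log\log n)^{1-1/r}}$ | $\Theta\big(n^{1+1/r}(\log n)^{1-1/r}\big)$ |

*Table 1: Deterministic sorting.*

The median problem had a similar gap, which we also close (Table 2).

| Rounds | Previous lower bound [AA88a] | Previous upper bound [Pip87] | This paper |
|---|---|---|---|
| $2$ | $n^{4/3}(\log n)^{2/3}$ | $n^{4/3}(\log n)^{4/3}$ | $\Theta\big(n^{4/3}(\log n)^{2/3}\big)$ |
| $r\ge3$ | $n^{1+\alpha}(\log n)^{2\alpha}$ | $n^{1+\alpha}(\log n)^{2-2\alpha}$ | $\Theta\big(n^{1+\alpha}(\log n)^{1-\alpha}\big)$ |

*Table 2: Deterministic median, with $\alpha=1/(2^r-1)$.*

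Both results are special cases of theorems about sorted top-$k$ and top-$k$. We also determine how much of the order can be learned in a single round.

### 1.1 Related Work

Häggkvist and Hell [HH81] proved the lower bound $\Omega(n^{1+1/r})$ for sorting. Bollobás and Thomason [BT83] sorted in two rounds with $O(n^{3/2}\log n)$ comparisons. Pippenger [Pip87] based both sorting and selection on expanding graphs, and the outer recursions of our algorithms follow his. Finer analyses of random graphs then saved powers of $\log\log n$ [AA88a, BB88, Bol88]. See [GGK03] for a survey and [Tre23] for a more recent account of the best bounds.

Approximate sorting in one round was proposed by Rabin (see [AA88a]). Determining all but $o(n^2)$ relations requires $\omega(n\log n)$ comparisons [AA88a, BB87]. Bollobás and Brightwell [BB87] showed that a random graph achieves this only with $\omega(n\log n\log\log n/\log\log\log n)$ edges. So an optimal result needs a different kind of graph.

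As in the earlier upper bounds in the tables, our graphs are shown to exist by a probabilistic argument. Explicit constructions with $n^{1+1/r+o(1)}$ comparisons appear in [WZ99]. Randomized and noisy versions of these problems are studied in [BMW16, BMP19].

## 2 Model and Preliminaries

There are $n$ items with a hidden ranking, in which rank $1$ is best. We consider three problems.

- **Sorted top-$k$:** list the best $k$ items in order.
- **Sorting:** sorted top-$n$.
- **Top-$k$:** find the set of the best $k$ items. By symmetry we take $k\le n/2$.

Our top-$k$ algorithms also find the item of rank $k$, and our top-$k$ lower bounds also hold if only that item is required. The median is the case $k=\lfloor n/2\rfloor$.

In each round, an algorithm chooses a graph on the items, as a function of earlier answers, and learns the better endpoint of every edge. Comparisons are noiseless. Algorithms are deterministic and must always be correct. The sample complexity is the worst-case total number of comparisons, and other computation is free.

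The number of rounds $r$ is fixed, and implicit constants may depend on it. We assume $n$ is large enough whenever needed. Logarithms are natural unless a base is shown.

Fix a graph $G$ and a ranking. Write $y\succeq_G x$ if $G$ has a path from $y$ to $x$, possibly of length zero, along which ranks increase. These are the relations implied by comparing the edges of $G$. Put
$$\mathrm{up}(x)=\{y:y\succeq_G x\},\qquad \mathrm{down}(x)=\{y:x\succeq_G y\}.$$
A pair is *unresolved* if it is incomparable under $\succeq_G$. Let $\mathrm{unr}(x)$ be the number of unresolved pairs containing $x$. The interval
$$J(x)=\{\,|\mathrm{up}(x)|,\ \dots,\ n+1-|\mathrm{down}(x)|\,\}$$
can be computed from the answers. It contains the rank of $x$, and $|J(x)|=\mathrm{unr}(x)+1$. We call $x$ a *candidate* for rank $k$ if $k\in J(x)$.

## 3 Main Results and Proof Overviews

This section states the results and describes the arguments. The warm-up is proved here, and the remaining proofs are in the appendices.

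### 3.1 Sorting and Sorted Top-$k$

Let $K_r=(n^{2r-2}\log n)^{1/(2r-1)}$.

**Theorem 1.** *Fix $r\ge2$. For $K_r\le k\le n$, the deterministic $r$-round sample complexity of sorted top-$k$ is*
$$\Theta\big(n^{2/r}(k\log n)^{1-1/r}\big).$$
*In particular, that of sorting is $\Theta(n^{1+1/r}(\log n)^{1-1/r})$.*

In this range the randomized complexity is $\Theta(n^{2/r}k^{1-1/r})$ [BMP19]. So randomness saves a factor of exactly $\Theta((\log n)^{1-1/r})$. For two rounds we cover every $k$.

**Theorem 2.** *For $1\le k\le n$, the deterministic $2$-round sample complexity of sorted top-$k$ is $\Theta\big(n\sqrt{k\log(2k)}+n^{4/3}(\log(2k))^{2/3}\big)$.*

The algorithm for Theorem 1 uses its first round to leave few candidates for each rank. It then sorts the candidates for each block of ranks in parallel. The improvement comes from the first-round graph, which is described in Sections 3.2 and 3.3.

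For the lower bound, the adversary must gain a factor $\log n$ in each of the first $r-1$ rounds. The bound of [AA88a] corresponds to gaining it once. In a graph of density $\rho$, independent sets may have size only $O(1/\rho)$. In our parameter range, however, there are always two sets of size $\Omega(\log n/\rho)$ with no edge between them. The adversary keeps many such pairs of sets mutually incomparable.

The difficulty is that the algorithm learns relations inside each set, and these constrain later answers. We keep each set divided into few levels, each of which is an antichain. In the next round we slide the two sets past each other until the portions that line up have few edges between them. We then repeat the construction inside those portions. Appendix B has the details.

### 3.2 Warm-up: Small $k$ in Two Rounds

To discard an item, it is enough to know $k$ items that are better than it. This suggests the following notion.

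Call a graph *$(M,s)$-branching* if, for every ranking and every set $S$ of at least $M$ items, some $x\in S$ has $|\mathrm{up}(x)\cap S|\ge s$. By reversing the ranking, we may equivalently use $\mathrm{down}$ in place of $\mathrm{up}$. Adding edges preserves the property.

Our branching graphs are unions of cliques. Each item gets $t$ labels, and two items are compared if they agree in some coordinate. The labels form a lossless expander (see [CRVW02]), whose existence is standard.

**Lemma 3.** *Let $s,q$ be positive integers with $q>16s$, and let $t=\lceil 4\log(4n)/\log(q/(16s))\rceil$. There are maps $f_1,\dots,f_t:[n]\to[q]$ such that*
$$\sum_{i=1}^t|f_i(T)|\ge\tfrac34\,t|T|\qquad\text{whenever }|T|\le s,\tag{1}$$
*and such that the graph $H$, which joins $x\neq y$ if $f_i(x)=f_i(y)$ for some $i$, has at most $tn^2/q$ edges.*

*Proof.* Choose all values independently and uniformly. Fix $T$ of size $j\le s$ and reveal its $tj$ values one at a time. Given the past, each value repeats an earlier value of the same map with probability at most $s/q$. Hence more than $tj/4$ repeats occur with probability at most
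$$2^{tj}(s/q)^{tj/4}=(16s/q)^{tj/4}\le(4n)^{-j}.$$
So (1) fails with probability at most $\sum_{j\ge1}4^{-j}=1/3$. The expected number of edges is at most $tn^2/(2q)$, so the edge bound fails with probability at most $1/2$. ∎

**Lemma 4.** *Let $d=\lceil\log_2s\rceil$. The graph $H$ is $(M,s)$-branching for every $M>2qd$.*

*Proof.* Fix a ranking. Say that $x\in T$ *leads $T$ in coordinate $i$* if $x$ is the best item $y\in T$ with $f_i(y)=f_i(x)$. The number of such pairs $(x,i)$ is $\sum_i|f_i(T)|\le tq$.

Let $|S_0|\ge M$. Obtain $S_{j+1}$ from $S_j$ by deleting the items that lead $S_j$ in at least $t/2$ coordinates. Each step deletes at most $2q$ items, so there is an item $x\in S_d$. Let $T_j=\mathrm{up}(x)\cap S_j$, and suppose for a contradiction that $|T_0|<s$.

Take $j<d$ and $y\in T_{j+1}$. For more than $t/2$ coordinates $i$, some $z\in S_j$ is better than $y$ and has $f_i(z)=f_i(y)$. Such a $z$ is adjacent to $y$, so $z\in T_j$. Thus $y$ fails to lead $T_j$ in more than $t/2$ coordinates. By (1),
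$$\tfrac34t|T_j|\le\sum_i|f_i(T_j)|\le t|T_j|-\tfrac12t|T_{j+1}|.$$
Hence $|T_j|\ge2|T_{j+1}|$. Since $x\in T_d$, we get $|T_0|\ge2^d\ge s$, a contradiction. ∎

**Corollary 5.** *For integers $s\ge2$ and $s^2\le M\le n$, there is an $(M,s)$-branching graph on $n$ items with*
$$O\Big(\frac{n^2}{M}\cdot\frac{\log n}{\log M}\cdot\log s\Big)\ \text{ edges.}$$

*Proof.* If $M$ is below an absolute constant, use the complete graph. Otherwise let $d=\lceil\log_2s\rceil$ and $q=\lfloor M/(3d)\rfloor$. Then $q\ge M/(4d)$ and $q/(16s)\ge\sqrt M/(64d)\ge M^{1/4}$. So $t=O(\log n/\log M)$, and Lemmas 3 and 4 apply. ∎

**Corollary 6.** *For $k\le n^{1/4}$, sorted top-$k$ can be solved in two rounds with $O(n^{4/3}(\log(2k))^{2/3})$ comparisons.*

*Proof.* Let $M=\lceil n^{2/3}(\log(2k))^{1/3}\rceil$. In round 1, use an $(M,k+1)$-branching graph with $O(n^2\log(2k)/M)$ edges. Fewer than $M$ items have $|\mathrm{up}(x)|\le k$, and they include the best $k$. In round 2, compare all pairs of them. ∎

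### 3.3 Approximate Sorting in One Round

The next theorem drives our algorithms.

**Theorem 7.** *For all integers $n\ge2$ and $1\le W\le n$, there is a graph on $n$ items with $O(n^2\log n/W)$ edges such that, for every ranking, each rank has at most $W$ candidates.*

The corresponding bound in [Pip87] has $(\log n)^2$ in place of $\log n$. Informally, the set of items known to lie below a given item must grow through many stages. In a random graph the adversary can delay each stage by a logarithmic factor, and the two losses multiply.

Corollary 5 avoids these delays, but only until the set has size about $\sqrt W$. We add a random graph to go from $\sqrt W$ to $\Omega(W)$ in a single step. Branching holds inside every large set, so we can pack such a set with about $\sqrt W$ disjoint groups, each known to lie below one item. Between two packings, the pattern of adjacent groups takes only $O(W)$ bits to describe. This is few enough for a union bound. The two graphs each cost one logarithm, and their costs add.

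It follows that every interval of $\Theta(W)$ ranks contains an item with only $O(W)$ unresolved pairs. These items take the place of random pivots. The proof is in Appendix A.

Theorem 7 is optimal, even for the total number of unresolved pairs. Let $U(n,p)$ be the minimum, over graphs with at most $p$ edges, of the worst-case number of unresolved pairs.

**Theorem 8.** *For $n\log n\le p\le n^2/10^4$, we have $U(n,p)=\Theta(n^3\log n/p)$. Consequently, $U(n,p)=o(n^2)$ if and only if $p/(n\log n)\to\infty$.*

The upper bound is the new part. Lower bounds of this kind are due to [AA88a, BB87], and we include a proof in Appendix D.

### 3.4 Top-$k$ and the Median

**Theorem 9.** *Fix $r\ge2$ and $\varepsilon>0$, and let $\alpha=1/(2^r-1)$. For $n^{1-3\alpha+\varepsilon}\le k\le n/2$, the deterministic $r$-round sample complexity of top-$k$ is*
$$\Theta\big(n^{1+\alpha}(\log n)^{1-\alpha}\big).$$
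*For $r=2$, it is $\Theta(n^{4/3}(\log(2k))^{2/3})$ for all $1\le k\le n/2$.*

The algorithm applies Theorem 7 repeatedly to the candidates for rank $k$. The adversary keeps one set of items around rank $k$, each comparable with few others in the set. A much smaller random subset is then nearly an antichain, and it can be moved to rank $k$. This lets the adversary start afresh and gain a logarithmic factor in every round but the last. See Appendix C.

## 4 Conclusion and Open Problems

We have determined the deterministic sample complexity of sorting and of the median, up to constant factors, for every fixed number of rounds. For $r\ge3$, our tight bounds for top-$k$ and sorted top-$k$ require $k$ to be large. Our constants also depend on $r$.

**Open Problem 10.** Find tight deterministic bounds for the remaining values of $k$, and for $r$ growing with $n$.

Our graphs can be sampled efficiently, but we do not know how to construct them deterministically in polynomial time.

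**Open Problem 11.** Give an explicit construction that matches Theorem 7.

## Appendix A. The One-Round Graph

Here we prove Theorem 7. If $W<288$, the complete graph suffices. Otherwise put
$$b=\lfloor\sqrt{W/72}\rfloor\ge2,\qquad w=b^2=\Theta(W).$$
By Corollary 5 there is a $(w,b)$-branching graph $H$ with $O(n^2\log n/w)$ edges. We combine it with the following graph.

**Lemma 12.** *There is a graph $F$ on the items, with at most $10n^2\log n/w$ edges, that has the following property. For any pairwise disjoint sets $D_1,\dots,D_b,U_1,\dots,U_b$, each of size $b$, some $U_j$ has an edge to more than $b/2$ of the sets $D_i$.*

*In particular, any two disjoint sets of size at least $w$ are joined by an edge of $F$.*

*Proof.* If $10\log n\ge w$, take the complete graph. Otherwise include each edge independently with probability $10\log n/w$.

A violation is specified by the $2b$ sets and by a collection of at least $w/2$ index pairs $(i,j)$ with no edge between $D_i$ and $U_j$. There are at most $n^{2w}2^w\le n^{3w}$ specifications. Each one forbids at least $w^2/2$ distinct edges, so it occurs with probability at most $n^{-5w}$.

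The property therefore fails with probability at most $n^{-2w}<1/2$. By Markov's inequality, the edge bound fails with probability at most $1/2$. ∎

Let $G=H\cup F$, which has $O(n^2\log n/W)$ edges. Fix any ranking. In the rest of this appendix, $\mathrm{up}$ and $\mathrm{down}$ refer to $G$.

**Lemma 13.** *The graph $G$ is $(6w,w)$-branching.*

*Proof.* First note that every set $T$ of at least $2w$ items contains items $x_1,\dots,x_b$ and pairwise disjoint $b$-element sets $D_i\subseteq T\cap\mathrm{down}(x_i)$. Indeed, choose the sets one at a time. At least $w$ items are unused before each choice, and we apply $(w,b)$-branching to them. The same holds with $\mathrm{up}$ in place of $\mathrm{down}$.

Now let $|S|=6w$. Let $A$ consist of the best $2w$ items of $S$, and let $Z=S\setminus A$. Choose the items $x_i$ and sets $D_i$ inside $A$. Call $y\in Z$ *poor* if $y\in\mathrm{down}(x_i)$ for at most $b/2$ indices $i$.

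Suppose there are at least $2w$ poor items. Among them we can find items $y_1,\dots,y_b$ and disjoint $b$-element sets $U_j\subseteq\mathrm{up}(y_j)$. By Lemma 12, some $U_j$ has an edge to more than $b/2$ of the sets $D_i$. The better endpoint of such an edge lies in $D_i$, because all of $A$ is better than all of $Z$. So $x_i\succeq_G y_j$ for more than $b/2$ indices $i$. This is impossible, since $y_j$ is poor.

Hence more than $2w$ items of $Z$ are not poor, and
$$\sum_{i=1}^b|\mathrm{down}(x_i)\cap Z|>2w\cdot\frac b2=wb.$$
So some $x_i$ has $|\mathrm{down}(x_i)\cap S|\ge w$. ∎

**Lemma 14.** *Every set $I$ of $12w$ consecutively ranked items contains an item $z$ with $\mathrm{unr}(z)<12w$.*

*Proof.* By Lemma 13, fewer than $6w$ items $x\in I$ have $|\mathrm{up}(x)\cap I|<w$. The same is true for $\mathrm{down}$. So some $z\in I$ has both $|\mathrm{up}(z)\cap I|\ge w$ and $|\mathrm{down}(z)\cap I|\ge w$.

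Consider the items ranked after $I$ that are not in $\mathrm{down}(z)$. They have no edge to $\mathrm{down}(z)\cap I$, so by Lemma 12 there are at most $w-1$ of them. Likewise, at most $w-1$ items ranked before $I$ lie outside $\mathrm{up}(z)$. Within $I$, at most $12w-(2w-1)$ items are incomparable with $z$. The total is at most $12w-1$. ∎

*Proof of Theorem 7.* Fix $k$. We claim that at most $36w$ candidates for rank $k$ have true rank at most $k$. This is clear if $k\le24w$.

Otherwise, Lemma 14 gives an item $z$ with rank in $[k-24w,\,k-12w-1]$ and $\mathrm{unr}(z)<12w$. Then $\max J(z)<k$. Every $x\in\mathrm{up}(z)$ has $\mathrm{down}(x)\supseteq\mathrm{down}(z)$, so $\max J(x)<k$ and $x$ is not a candidate. Thus a candidate of rank at most $k$ is either ranked after $z$ or incomparable with $z$. There are at most $24w+12w$ such items, which proves the claim.

By symmetry, at most $36w$ candidates have true rank at least $k$. The total is at most $72w\le W$. ∎

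## Appendix B. Sorting and Sorted Top-$k$

Theorem 1 follows from Lemmas 15 and 18. We deduce Theorem 2 at the end of this appendix.

### B.1 Algorithms

> **Algorithm 1: $r$-round sorted top-$k$, for $r\ge2$ and $k\ge K_r$.**
>
> 1. Set $W=\lceil(n^2/k)^{1-1/r}(\log n)^{1/r}\rceil$.
> 2. **Round 1.** Compare the edges of the graph of Theorem 7.
> 3. Split $\{1,\dots,k\}$ into $\lceil k/W\rceil$ intervals $I$ of size at most $W$. Let $Q_I=\{x:J(x)\cap I\ne\emptyset\}$ and $a_I=|\{x:\max J(x)<\min I\}|$.
> 4. **Rounds 2 to $r$.** Sort all the sets $Q_I$ in parallel. Do this recursively if $r>2$, and by comparing all pairs if $r=2$.
> 5. For each $i\in I$, assign rank $i$ to the $(i-a_I)$-th best item of $Q_I$.

**Lemma 15.** *Algorithm 1 is correct and uses $O(n^{2/r}(k\log n)^{1-1/r})$ comparisons.*

*Proof.* Let $i\in I$. The item of rank $i$ lies in $Q_I$. The better items that are missing from $Q_I$ are exactly those counted by $a_I$. This proves correctness.

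An item of $Q_I$ either has its true rank in $I$ or is a candidate for an endpoint of $I$. Hence $|Q_I|\le3W$. The assumption $k\ge K_r$ gives $W\le k$.

We use induction on $r$. The recursive calls are valid because $K_r\le n$ for all $r$ and $n$. Sorting one set $Q_I$ in $r-1$ rounds costs $O(W^{1+1/(r-1)}(\log n)^{1-1/(r-1)})$, and this also holds when $r=2$. So the total cost is
$$O\Big(\frac{n^2\log n}{W}+k\,W^{1/(r-1)}(\log n)^{1-1/(r-1)}\Big).$$
With our choice of $W$, both terms are $O(n^{2/r}(k\log n)^{1-1/r})$. ∎

### B.2 Lower Bounds

Our adversaries maintain a partial order that contains every answer given so far, and they only add relations to it. We use the following observation about the last round.

**Swap principle.** Suppose that, before the last round, two linear extensions of the adversary's order differ only by exchanging two consecutive items $x,y$, and that they require different outputs. Then the last round must compare $x$ with $y$. Otherwise the two rankings would produce the same answers throughout.

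The next lemma is a form of the Kővári–Sós–Turán argument [KST54].

**Lemma 16.** *Let $X,Y$ be disjoint sets of size $v$, with at most $\sigma v^2$ edges between them, where $0<\sigma\le1/8$. Let $a$ be a positive integer with $a\le(v/2)e^{-8\sigma a}$. Then there are $a$-element subsets of $X$ and of $Y$ with no edge between them.*

*Proof.* At least $v/2$ vertices of $Y$ have at most $2\sigma v$ neighbors in $X$. Draw $a\le v/2$ elements of $X$ uniformly without replacement. Each of these vertices of $Y$ has no neighbor in the sample with probability at least $(1-4\sigma)^a\ge e^{-8\sigma a}$. So the expected number of vertices of $Y$ with no neighbor in the sample is at least $a$. ∎

An *$(m,h)$-ladder* is a partial order on two disjoint sets of size $m$, called its *sides*. Each side is partitioned into a sequence of at most $h$ *levels*. One item is better than another exactly when they are on the same side and the first lies in an earlier level.

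A *stack* is a sequence of disjoint *pieces*, each of which is a ladder or a single item. Every item of an earlier piece is better than every item of a later piece.

The following lemma is one round of the adversary's strategy.

**Lemma 17.** *Let $P$ be an $(m,h)$-ladder, and let $G$ be a graph on its items with at most $\rho m^2$ edges. Let $g\ge20000$ and $m'\ge1$ be integers, and suppose that*
$$\rho\le\frac1{640},\qquad \rho m\ge g^2h,\qquad m'\le\frac{\log g}{1280\rho}.$$
*Then $P$ extends to a stack in which every edge of $G$ joins comparable items, and in which at least $m/(16m')$ pieces are $(m',g^2h)$-ladders.*

*Proof.* **Step 1: coloring.** Call an item *heavy* if its degree in $G$ is at least $40\rho m$. There are at most $m/20$ heavy items. Color the other items properly and greedily, and give all heavy items one extra color. This uses at most $42\rho m$ colors.

List each side by level, and within each level by color. A *run* is the set of items of one side with a given level and color. Each side has at most $42\rho mh$ runs. A run without heavy items is independent in $G$.

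**Step 2: segments.** Put $u=\lceil g/\rho\rceil$ and $q=\lfloor m/u\rfloor$. Since $u\le2g/\rho\le m$,
$$q\ge\frac m{2u}\ge\frac{\rho m}{4g}\ge100h.\tag{2}$$
Cut the first $qu$ items of the two lists into consecutive segments $X_1,\dots,X_q$ and $Y_1,\dots,Y_q$ of size $u$. By (2), the following bounds hold on each side.

- At most $h\le0.01q$ segments meet more than one level.
- The heavy items form at most $h$ runs, so they meet at most $m/(20u)+2h\le0.12q$ segments.
- A segment that meets more than $g^2h$ runs contains the first item of at least $g^2h$ runs. There are at most $42\rho m/g^2\le168q/g\le0.01q$ such segments.

Call the remaining segments *good*. Each side has at least $0.86q$ good segments.

**Step 3: sliding.** Call $(i,j)$ *usable* if $X_i$ and $Y_j$ are good and have at most $20\rho u^2$ edges between them. At most $m^2/(20u^2)\le q^2/5$ pairs violate the edge condition. So at least $(0.86^2-0.2)q^2\ge q^2/2$ pairs are usable.

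The difference $j-i$ takes fewer than $2q$ values. We can therefore select at least $q/4$ usable pairs with the same difference.

**Step 4: extracting ladders.** Fix a selected pair $(i,j)$. We repeatedly remove $m'$-element subsets of $X_i$ and of $Y_j$ that have no edge between them.

Suppose $v\ge u/2$ items remain in each segment. There are at most $80\rho v^2$ edges between the remaining sets, and
$$\frac v2\,e^{-640\rho m'}\ge\frac g{4\rho}\,g^{-1/2}\ge m'.$$
So Lemma 16, with $\sigma=80\rho$, allows another removal. Thus $(i,j)$ yields at least $u/(2m')$ pairs of subsets. All selected pairs together yield at least $qu/(8m')\ge m/(16m')$.

Make each extracted pair of subsets into a ladder, whose levels are their intersections with the runs. Because the segments are good, this is an $(m',g^2h)$-ladder and its levels are independent in $G$. No edge joins its two sides. So every edge of $G$ inside it joins comparable items.

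**Step 5: forming the stack.** The selected pairs have a common difference. Hence we can interleave the two lists so that each selected $X_i\cup Y_j$ is an interval. The result is a linear extension of $P$.

Each selected $X_i\cup Y_j$ is an antichain of $P$, because a good segment lies within one level. We may therefore rearrange this interval so that each new ladder occupies consecutive positions, and still have a linear extension of $P$.

Take the new ladders and the leftover single items, in this order, as the pieces of the stack. Two items that are comparable in $P$ lie in different pieces and appear in the correct order. So the stack extends $P$. Every edge of $G$ either joins different pieces or was handled in Step 4. ∎

**Lemma 18.** *For fixed $r\ge2$ and $K_r\le k\le n$, every deterministic $r$-round algorithm for sorted top-$k$ makes $\Omega(n^{2/r}(k\log n)^{1-1/r})$ comparisons on some input.*

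*Proof.* Put
$$L=\log n,\qquad \gamma=\Big(\frac{n^2}{kL}\Big)^{1/r},\qquad B=kL\gamma=n^{2/r}(kL)^{1-1/r}.$$
We may assume that the algorithm always makes at most $B$ comparisons, since otherwise we are done.

We have $n^2/B=\gamma^{r-1}$ and $\gamma\ge(n/L)^{1/r}$. The quantity $L\gamma^{r-1}$ decreases with $k$ and equals $K_r$ at $k=K_r$. Hence
$$L\gamma^{r-1}\le K_r\le k,\qquad B/n\ge nL/K_r\ge n^{1/(2r-1)}.$$
Let $g=\lfloor n^{1/(4r^2)}\rfloor$. Then $\log g=\Theta(L)$ and $g^{2r}=o(\min\{\gamma,B/n\})$.

We maintain the following invariant after round $i$, for $1\le i\le r-1$. The adversary's order is a stack with $\ell_i$ ladders. They are all $(m_i,g^{2i})$-ladders, they all lie within the first $k$ positions, and
$$m_i=\Theta(L\gamma^{r-i}),\qquad \ell_im_i=\Theta(k).\tag{3}$$
To *discard* a ladder means to replace it by one of its linear extensions.

**Round 1.** Let $m_0=\lfloor n/2\rfloor$. Regard $2m_0$ of the items as an $(m_0,1)$-ladder, and put the remaining item, if there is one, last. Let $\rho=B/m_0^2=\Theta(\gamma^{1-r})$. Then $\rho=o(1)$ and $\rho m_0\ge B/n\ge g^2$. Apply Lemma 17 with
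$$m'=m_1=\Big\lfloor\frac{\log g}{1280\rho}\Big\rfloor=\Theta(L\gamma^{r-1}).$$
Note that $m_1\le L\gamma^{r-1}/5120\le k/5120$.

The lemma gives at least $m_0/(16m_1)\ge k/(48m_1)$ ladders. Move $\ell_1=\lfloor k/(48m_1)\rfloor$ of them to the front, and discard the rest. Moving pieces is allowed because no answers have been given yet. Answer round 1 according to the resulting stack. The invariant now holds.

**Round $i+1$, for $1\le i\le r-2$.** At least half of the ladders contain at most $2B/\ell_i$ of this round's comparisons. Discard the other ladders. Put $\rho=2B/(\ell_im_i^2)$. By (3),
$$\rho=\Theta(\gamma^{-(r-1-i)})=o(1),\qquad \rho m_i=\Theta(L\gamma)\ge g^{2i+2}.$$
Apply Lemma 17 inside each remaining ladder, with $m'=m_{i+1}=\lfloor\log g/(1280\rho)\rfloor$. The new stack answers all comparisons of this round. We have $m_{i+1}=\Theta(L\gamma^{r-1-i})$ and $\ell_im_i/32\le\ell_{i+1}m_{i+1}\le k$, so the invariant is preserved.

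**Round $r$.** Let $x,y$ lie on opposite sides of a ladder. The two sides can be interleaved arbitrarily, so some linear extension makes $x,y$ consecutive. Exchanging them gives another linear extension, with a different sorted top-$k$. By the swap principle, the last round compares $x$ with $y$. It therefore makes at least
$$\ell_{r-1}m_{r-1}^2=\Theta(kL\gamma)=\Theta(B)$$
comparisons. ∎

*Proof of Theorem 2.* For $k\ge K_2$, the first term dominates up to a constant factor, and the claim is Theorem 1.

For $k<K_2$, the second term dominates up to a constant factor. The lower bound then follows from Lemma 22 below, because sorted top-$k$ determines top-$k$. The upper bound is Corollary 6 if $k\le n^{1/4}$. If $n^{1/4}<k<K_2$, run Algorithm 1 with $\lceil K_2\rceil$ in place of $k$. This costs $O(n^{4/3}(\log n)^{2/3})$, and here $\log n=\Theta(\log(2k))$. ∎

## Appendix C. Top-$k$ and the Median

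Throughout, $\alpha=1/(2^r-1)$. The upper bounds in Theorem 9 follow from Lemma 19, together with Corollary 6 when $r=2$ and $k\le n^{1/4}$. The lower bounds are Lemma 22.

### C.1 Algorithms

**Lemma 19.** *For fixed $r\ge1$ and all $1\le k\le n$, the top-$k$ set and the item of rank $k$ can be found in $r$ rounds with $O(n^{1+\alpha}(\log n)^{1-\alpha})$ comparisons.*

*Proof.* For $r=1$, compare all pairs. For $r\ge2$, apply Theorem 7 with $W=\lceil n^{1-\alpha}(\log n)^\alpha\rceil$. Let $Q$ be the set of candidates for rank $k$, so $|Q|\le W$.

Let $a$ be the number of items with $\max J(x)<k$. These items have rank less than $k$, and all other non-candidates have rank greater than $k$. It remains to solve the problem on $Q$ for rank $k-a$, in $r-1$ rounds.

Let $\beta=1/(2^{r-1}-1)$. By induction, the total cost is
$$O\big(n^2\log n/W+W^{1+\beta}(\log n)^{1-\beta}\big).$$
Since $(1-\alpha)(1+\beta)=1+\alpha$, both terms are $O(n^{1+\alpha}(\log n)^{1-\alpha})$. ∎

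### C.2 Lower Bounds

A partial order is *$g$-thin* if each item is comparable with at most $g$ other items. Orientations of sparse graphs that imply few relations underlie the lower bounds of [AA88a, BB87]. The next two lemmas let us use this idea in every round.

**Lemma 20.** *Let $P$ be a $g$-thin order on $m$ items, and let $G$ be a graph on these items with at most $B$ edges. Let $\lambda,m'$ be positive integers with*
$$16(g+1)m'\le m,\qquad 32Bm'\le\lambda m^2.$$
*Then there are an antichain $A$ of $P$ of size $m'$ and a ranking of $A$ for which $\succeq_{G[A]}$ is $2(e^{\lambda-1}-1)$-thin.*

*Proof.* Choose a uniformly random set of $a=4m'$ items. A given pair is chosen with probability at most $a^2/m^2$.

The expected number of chosen items that are comparable in $P$ with another chosen item is at most $ga^2/m\le a/4$. The expected number with at least $\lambda$ chosen neighbors in $G$ is at most $2Ba^2/(\lambda m^2)\le a/4$. Delete the items of both kinds. For some outcome, this leaves an antichain $A'$ of size at least $2m'$ such that $G[A']$ has maximum degree at most $\lambda-1$.

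Rank $A'$ uniformly at random. At most $(\lambda-1)^j$ paths of length $j\ge1$ start at a given item. Each is monotone, in one direction or the other, with probability $2/(j+1)!\le1/j!$. So in expectation the item is comparable under $\succeq_{G[A']}$ with at most $e^{\lambda-1}-1$ others.

Fix a ranking for which the average over $A'$ is at most this value. At least half of the items of $A'$ are then comparable with at most $2(e^{\lambda-1}-1)$ others. Let $A$ consist of $m'$ such items. Passing from $G[A']$ to $G[A]$ creates no new relations. ∎

**Lemma 21.** *Let $A$ be an antichain of a $g$-thin order $P$ on $m$ items. Let $j$ be an integer with $g|A|\le j\le m-(g+1)|A|$. Then $P$ has a linear extension in which $A$ occupies positions $j+1,\dots,j+|A|$. Permuting $A$ within these positions gives another linear extension.*

*Proof.* Let $A^+$ be the set of items better than some member of $A$, and let $A^-$ be the set of items worse than some member. Since $A$ is an antichain, the sets $A^+,A,A^-$ are disjoint. Let $Z$ be the set of all other items.

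List $A^+$, then $Z$, then $A^-$, each in an order consistent with $P$. This is a linear extension of $P$ restricted to the complement of $A$. Items of $Z$ are incomparable with all of $A$, so we may insert $A$, in any order, at any point between $A^+$ and $A^-$. This realizes every $j$ with $|A^+|\le j\le m-|A|-|A^-|$. Finally, $|A^+|$ and $|A^-|$ are at most $g|A|$. ∎

**Lemma 22.** *Fix $r\ge2$ and $\varepsilon>0$, and let $1\le k\le n/2$. If $r\ge3$, assume that $k\ge n^{1-3\alpha+\varepsilon}$. Every deterministic $r$-round algorithm that finds the top-$k$ set, or the item of rank $k$, makes $\Omega(n^{1+\alpha}(\log(2k))^{1-\alpha})$ comparisons on some input.*

*Proof.* Let $\delta=1/30$ if $r=2$, and $\delta=\min\{\alpha,\varepsilon\}/10$ otherwise. Put
$$\lambda=1+\lfloor\delta\log k\rfloor,\qquad g=2(e^{\lambda-1}-1)\le2k^\delta,\qquad B=n^{1+\alpha}\lambda^{1-\alpha}.$$
Since $\lambda=\Theta(\log(2k))$, we must show that $\Omega(B)$ comparisons are needed. We may assume that the algorithm always makes at most $B$.

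Define $m_0=n$ and $m_{i+1}=\lfloor\lambda m_i^2/(32B)\rfloor$. By induction,
$$m_i=\Theta\big(\lambda\,(n/\lambda)^{1-(2^i-1)\alpha}\big)\qquad(0\le i\le r-1).$$
In particular, $m_{r-1}=\Theta(\sqrt B)$. The choice of $\delta$ gives
$$(g+1)m_{i+1}=o(m_i)\qquad(0\le i\le r-2).\tag{4}$$
When $r\ge3$ we have $m_2=n^{1-3\alpha+o(1)}$, so also
$$(g+1)m_{i+1}=o(k)\qquad(1\le i\le r-2).\tag{5}$$

Let $k_i=\min\{k,\lfloor m_i/2\rfloor\}$. After round $i$, the adversary's order will consist of three consecutive parts:

1. a chain of $k-k_i$ items;
2. a set $S_i$ of $m_i$ items, carrying a $g$-thin order;
3. a chain of all the remaining items.

This holds for $i=0$, where the order on $S_0$ is even $0$-thin.

**Round $i+1$, for $0\le i\le r-2$.** Let $G$ be the graph of this round's comparisons inside $S_i$. By (4), Lemma 20 gives an antichain $S_{i+1}\subseteq S_i$ of size $m_{i+1}$. It also gives a $g$-thin order on $S_{i+1}$ that answers all comparisons inside that set.

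Apply Lemma 21 within $S_i$, with $A=S_{i+1}$ and $j=k_i-k_{i+1}\ge0$. The upper condition on $j$ follows from $j\le m_i/2$ and (4). If $i=0$, we use the lemma with thinness $0$, and the lower condition is trivial. If $i\ge1$, then (4) and (5) give $j\ge k_i-m_{i+1}\ge gm_{i+1}$.

Use the resulting linear extension for all pairs of $S_i$ that are not contained in $S_{i+1}$. Inside $S_{i+1}$, use the order from Lemma 20. This extends the previous order and answers the whole round. Exactly $k-k_i+j=k-k_{i+1}$ items precede $S_{i+1}$, as required.

**Round $r$.** We claim that $2g\le k_{r-1}-1$. This is clear if $g=0$. Otherwise $k\ge e^{1/\delta}\ge e^{30}$, so $2g\le4k^{1/30}\le k-1$. Since also $g=o(m_{r-1})$, the claim follows.

Hence Lemma 21 applies, with $j=k_{r-1}-1$, to any incomparable pair in $S_{r-1}$. It places the pair at ranks $k$ and $k+1$. Exchanging the two items changes both the top-$k$ set and the item of rank $k$. By the swap principle, the last round compares every such pair. Their number is at least
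$$m_{r-1}(m_{r-1}-1-g)/2=\Omega(B).\qquad∎$$

## Appendix D. The Number of Unresolved Pairs

*Proof of Theorem 8.* For the graph of Theorem 7 and any ranking, counting candidates gives
$$\sum_x(\mathrm{unr}(x)+1)=\sum_x|J(x)|\le nW.$$
Take $W=\lceil Cn^2\log n/p\rceil$, with $C$ large enough that the graph has at most $p$ edges. This proves the upper bound. If this $W$ exceeds $n$, the bound is trivial.

For the lower bound, let $G$ have at most $p$ edges. There are two cases.

**Case 1: $n^{3/2}\le p\le n^2/10^4$.** Apply Lemma 17 with
$$m=\lfloor n/2\rfloor,\quad h=1,\quad \rho=p/m^2,\quad g=\lfloor n^{1/5}\rfloor,\quad m'=\Big\lfloor\frac{\log g}{1280\rho}\Big\rfloor.$$
Then $m'=\Theta(n^2\log n/p)$. Rank the items by a linear extension of the resulting stack, placing the leftover item, if any, last. Every relation of $\succeq_G$ is a relation of the stack. So all pairs on opposite sides of a ladder are unresolved. There are at least $mm'/16=\Omega(n^3\log n/p)$ of them.

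**Case 2: $n\log n\le p<n^{3/2}$.** Put $\lambda=\lceil(\log n)/10\rceil$ and $m'=\lfloor\lambda n^2/(128p)\rfloor$. Then $\sqrt n\le m'\le n/128$. While at least $n/2$ items remain, apply Lemma 20 to them with the empty partial order, and remove the resulting set $A$.

Give each removed set consecutive ranks, in the order supplied by the lemma. A monotone path between two items of such a set stays inside it. Hence each removed item is comparable with at most $2n^{1/10}=o(m')$ others in its set. At least $n/2$ items are removed, so $\Omega(nm')=\Omega(n^3\log n/p)$ pairs are unresolved.

The last assertion of the theorem follows because $U(n,p)$ is non-increasing in $p$. ∎
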